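\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry,esint}
\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newcommand{\B}{\mathbb B}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathsf M}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\ddb}{\partial\bar\partial}

\title[Curvature under a lower Ricci bound]{Sharp Curvature Estimates for K\"ahler Metrics with a Lower Ricci Bound and for Conical K\"ahler-Einstein Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a K\"ahler ball with Ricci curvature bounded below and almost Euclidean volume, the curvature tensor is shown to equal a rank one tensor, determined by the Ricci curvature, up to an error which is uniformly bounded in $L^p$. Any exponent $p<2$ is reached, and $p=2$ is not. No upper bound on any curvature is assumed. As a consequence, conical K\"ahler-Einstein metrics approaching a smooth metric have curvature bounded in $L^p$, whatever the degrees and singularities of their divisors. The proof rests on a new estimate for second order Riesz transforms of closed positive $(1,1)$-currents.
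\end{abstract}

\section{Introduction}

K\"ahler-Einstein metrics with cone singularities along a divisor were constructed for all angles below $2\pi$ by Jeffres, Mazzeo and Rubinstein \cite{JMR}, Guenancia and P\u aun \cite{GP}, and Yao \cite{Yao}. In \cite{Yao}, as in the work of Chen, Donaldson and Sun \cite{CDS}, the conical metric is a limit of smooth metrics whose Ricci curvature is bounded from below but not from above. At the end of \cite{Yao} it is asked which estimates beyond the Laplacian estimate hold uniformly for these approximations. Their curvature cannot stay bounded in $L^p$ for any $p>1$, since it concentrates on the divisor. For a flat cone the part that concentrates is the Gauss curvature of the normal direction, a tensor of the form $S\,e\otimes\bar e\otimes e\otimes\bar e$.

The aim of this paper is to show that, on almost Euclidean balls, this is the only way in which the curvature of a K\"ahler metric with a lower Ricci bound can be large. Let $S=g^{i\bar j}\Ric_{i\bar j}$, and at each point let $e$ be a unit $(1,0)$-covector in the eigenspace of the largest Ricci eigenvalue.

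\begin{thm}\label{main}
Let $n\ge2$ and $1\le p<2$. There are $\delta>0$ and $C$, depending only on $n$ and $p$, with the following property. If $B(o,1)$ is a relatively compact ball in a K\"ahler manifold of complex dimension $n$, with $\Ric\ge-\delta\omega$ and with volume at least $1-\delta$ times that of the Euclidean unit ball, then
$$\int_{B(o,1/2)}\big|\Rm-S\,e\otimes\bar e\otimes e\otimes\bar e\big|^p\,dV\le C .$$
For $p=2$ no such $\delta$ and $C$ exist.
\end{thm}

In particular $|\Rm|-|S|$ is bounded in $L^p$. With the bound for $\int S$ of Liu and Sz\'ekelyhidi \cite{LS}, this also bounds $\int|\Rm|$ on such balls.

For the application, let $D$ be an effective $\mathbb R$-divisor on a compact K\"ahler manifold $X$, with arbitrary singularities. A \emph{weak conical K\"ahler-Einstein} metric will mean here a closed positive current $\omega$ with bounded potentials, which is a smooth K\"ahler metric on $X\setminus D$ and satisfies $\Ric(\omega)=\mu\omega+[D]$.

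\begin{thm}\label{conic}
Let $\omega_0$ be a smooth K\"ahler metric on $X$, and let $\omega_k\in[\omega_0]$ be weak conical K\"ahler-Einstein metrics with a fixed constant $\mu$ and divisors $D_k$. Suppose that $\omega_k\to\omega_0$ and $\Ric(\omega_k)\to\Ric(\omega_0)$ as currents. Then for every $1\le p<2$,
$$\limsup_{k\to\infty}\int_{X\setminus D_k}|\Rm(\omega_k)|^p\,\omega_k^n<\infty .$$
This is false for $p=2$, even when each $D_k$ has smooth support.
\end{thm}

Two typical situations are cone angles tending to $2\pi$ along a fixed divisor, and divisors in $|kL|$ with weight $1/k$. The linearized form of Theorem \ref{main} needs no smallness.

\begin{thm}\label{lin}
Let $u$ be a distribution on an open subset of $\mathbb C^n$ such that $\psi=\sum_iu_{i\bar i}$ is plurisubharmonic, and let $T=\ddb\psi$. Then
$$u_{i\bar jk\bar l}-T_{i\bar j}T_{k\bar l}/\tr T\in L^p_{loc}\quad\text{for all }p<2 .$$
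In particular the derivatives $u_{i\bar jk\bar l}$ are measures.
\end{thm}

The quotient is defined as a measure because it is homogeneous of degree one in $T$. If $\psi$ is only subharmonic, these derivatives need not be measures.

Under a \emph{two-sided} Ricci bound, almost Euclidean balls are regular by Anderson \cite{An}, and the curvature of a noncollapsed ball is bounded in $L^p$ for $p<2$ by Cheeger and Naber \cite{CN} and in $L^2$ by Jiang and Naber \cite{JN}. Under a lower bound alone, the closest results concern the scalar curvature. Its integral was bounded on almost Euclidean K\"ahler balls in \cite{LS}, and on all noncollapsed K\"ahler balls by Jiang and Liu \cite{JL}; see \cite{Sc} for the Riemannian case. We know of no earlier estimate in this setting with $p>1$ for the rest of the curvature. For a conical metric along a smooth divisor the curvature is in $L^2$ by Song and Wang \cite{SW}, but its norm depends on the divisor. Theorem \ref{main} is proved here only for almost Euclidean balls, and the general noncollapsed case remains open.

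Our method uses neither neck regions nor entropy. It uses that the Ricci form is closed and almost positive. The Chern-Levine-Nirenberg inequality then controls the product of its two largest eigenvalues, and we show that this product controls the square of the error in Theorem \ref{main}. Several tools are borrowed. The holomorphic charts are those of \cite{LS}. Lemma \ref{affine} is a holomorphic version of the transformation theorem of \cite{CJN}, and Lemma \ref{camp} follows Caffarelli's perturbation method \cite{Caf}. Section 3.3 uses partial balayage \cite{GS}, which Ouyang, Spector and Stockdale \cite{OSS} have used in place of the Calder\'on-Zygmund decomposition. What matters for us is that it preserves plurisubharmonicity.

In Section 2 we set up charts at all scales. Section 3 proves the estimate in Theorem \ref{main}, and Theorem \ref{lin}. Section 4 treats conical metrics and the failure at $p=2$. The last section lists some questions.

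\section{Setting Up on an Almost Euclidean Ball}

We write $\omega=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j$, with lengths normalized so that $g=I$ is Euclidean. We put $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$, and $\Delta_A=A^{i\bar j}\partial_i\partial_{\bar j}$ for a constant metric $A$. Metric balls are denoted by $B(x,\rho)$ and coordinate balls by $\B_t(x)$, with $\B_t=\B_t(0)$. When the center $x$ is understood,
$$\|f\|_{a,t}=\Big(\fint_{\B_t(x)}|f|^a\,dy\Big)^{1/a}.$$
Put $s=4n/(4n-1)$. Its conjugate exponent is $4n$, and $|y|^{1-2n}\in L^s_{loc}$.

Given $p$, we choose in turn a small $\kappa$, a large $q$, and small $\varepsilon,\eta,\delta$. The letter $N$ stands for constants depending only on $n$, while $c$ and $C$ may also depend on $p$.

For nonnegative Hermitian matrices let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues, and put
$$\sigma(P,P')=\tr P\,\tr P'-\tr PP',\qquad \sigma(P)=\sigma(P,P).$$
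This form is increasing in each argument, $\sigma(P,P')\ge\lambda_2(P)\tr P'$, and $\sigma(P)$ is comparable to $\lambda_1\lambda_2$. We use two standard facts about plurisubharmonic (psh) functions. The Chern-Levine-Nirenberg inequality reads
\begin{equation}\label{cln}
\int_{\B_R}\sigma(\ddb u,\ddb v)\le C\|u\|_{L^\infty(\B_{R+1})}\|v\|_{L^1(\B_{R+2})}.
\end{equation}
If $v\le0$ is psh on $\B_{2t}(x)$ and $v(x)\ge-m$, then by \cite[Theorem 4.4.5]{Ho}
\begin{equation}\label{skoda}
\fint_{\B_t(x)}e^{-cv/m}\le C .
\end{equation}

An \emph{$\eta$-chart} at $(x,\rho)$ is a holomorphic embedding $Z:B(x,100\rho)\to\mathbb C^n$ with $Z(x)=0$ and
$$\big|\,|Z(y)-Z(y')|-d(y,y')/\rho\,\big|\le\eta .$$
Its image contains $\B_{99}$. By \cite[Theorem 1.4]{LS}, for each $\eta>0$ there is $\delta'>0$ with the following property. If $B(x,\rho/\delta')$ is relatively compact, satisfies $\Ric>-\delta'\rho^{-2}\omega$, and is within Gromov-Hausdorff distance $\delta'\rho$ of a Euclidean ball, then an $\eta$-chart at $(x,\rho)$ exists, and $\omega$ has a potential bounded by $N\rho^2$ on its domain.

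In the situation of Theorem \ref{main}, all balls $B(x,\rho)$ with $x\in B(o,3/4)$ and $\rho\le1/8$ are almost Euclidean, by volume comparison and Colding's theorems \cite{Co}. We cover $B(o,1/2)$ by a bounded number of small balls and rescale. We may then assume that $\Ric\ge-\delta\omega$, and that $\eta'$-charts and bounded potentials exist at all $(x,\rho)$ with $x\in B(o,1000)$ and $\rho\le10$, for a fixed $\eta'$ much smaller than $\eta$. It remains to prove the estimate on a ball of definite size around $o$.

\begin{lem}\label{chart}
If $\eta$ and $\delta$ are small, then in any $\eta$-chart at such a pair $(x,\rho)$ the metric $\hat g=\rho^{-2}g$ satisfies $\hat g\ge c_0I$ on $\B_{50}$ and $\|\hat g-I\|_{L^q(\B_{50})}\le\varepsilon$. Here $c_0\in(0,1)$ depends only on $n$.
\end{lem}

\begin{proof}
The coordinates are harmonic, so $\hat g\ge c_0I$ on $\B_{80}$ by the Cheng-Yau gradient estimate. Consider a sequence with $\eta,\delta\to0$. By Cheeger and Colding \cite{CC}, $\hat g^{-1}\to I$ in $L^1(dV)$, so $\hat g\to I$ in Lebesgue measure. Let $\hat\phi$ be a bounded potential of $\hat g$. The function $v=-\log\det\hat g+\delta\rho^2\hat\phi$ is psh, is bounded above, and tends to $0$ in measure. Hence $v\to0$ in $L^1_{loc}$, and \eqref{skoda} shows that $e^{-v}$ is eventually bounded in $L^{2q}(\B_{50})$. Since $\hat g\le C(\det\hat g)I$, we get $\hat g\to I$ in $L^q$.
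\end{proof}

Let $z$ be ten times an $\eta'$-chart at $(o,10)$. From now on we work in these coordinates, on $\B_{100}$. There $g\ge c_0I$, and $g$ is bounded in $L^q$. Let $\phi$ be a bounded potential of $g$. Since $\Delta\phi=n$, we have $|\nabla\phi|_g\le C$. Put
$$\psi_0=-\log\det g,\qquad\psi=\psi_0+2\delta\phi,\qquad T=\ddb\psi=\Ric+2\delta g .$$
Then $\psi$ is strictly psh and bounded in $L^1$, and $-T\le\Ric\le T$. Let $\bar T_t(x)$ be the mean of $T$ on $\B_t(x)$. Lelong's monotonicity gives
\begin{equation}\label{lelong}
t^2\tr\bar T_t(x)\le C .
\end{equation}

\begin{lem}\label{affine}
For $x\in\B_1$ and $\rho\le1$ there is a complex matrix $H$, with $|H|\le C\rho^{-\kappa}$ and $|H^{-1}|\le C$, such that $H(z-x)/\rho$ is an $\eta$-chart at $(x,\rho)$. Consequently
\begin{equation}\label{balls}
\B_{c\rho^{1+\kappa}}(x)\subset B(x,\rho)\subset\B_{C\rho}(x),\qquad\|g\|_{q,t}\le Ct^{-N\kappa}\quad(t\le2).
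\end{equation}
\end{lem}

\begin{proof}
Let $Z$ be an $\eta_1$-chart and $Z'$ an $\eta'$-chart at $(x,\rho)$, with $\eta'<\eta_1$. The holomorphic map $\Phi=Z\circ Z'^{-1}$ is within $N\eta_1$ of an orthogonal map on $\B_{90}$. By the Cauchy estimates,
$$|\Phi'(0)^{\pm1}|\le1+N\eta_1,\qquad|\Phi(y)-\Phi'(0)y|\le N\eta_1|y|^2 .$$
So $\Phi'(0)^{-1}Z/\theta_0$ is an $(N\theta_0\eta_1+\eta'/\theta_0)$-chart at $(x,\theta_0\rho)$. For a small $\theta_0(n)$ and $\eta'\ll\eta_1$, it is again an $\eta_1$-chart.

Take $\eta_1=\theta_0\eta$ and iterate, starting from $Z=z-x$. This gives $\eta$-charts at all radii, and $|H|\le C\rho^{-\kappa}$ if $\eta$ is small. The bound on $H^{-1}$ follows from $g\ge c_0I$. The estimates \eqref{balls} follow from Lemma \ref{chart}.
\end{proof}

\section{Uniform Curvature Estimate}

We can afford to lose small powers of the radius $t$ and of a level $\Lambda\ge2$. We therefore write $a\preceq b$ for $a\le C(\Lambda/t)^{N\kappa}b$.

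\subsection{Derivatives in a fixed direction}

\begin{lem}\label{camp}
Let $x\in\B_1$ and $t\le1$. Suppose that $\int_{\B_3}|h|\,dV\le m$, and that $\|\Delta h\|_{s,u}\le m$ for all $u\in[t,2]$. Then $\|dh-\gamma\|_{s,t}\preceq tm$ for some constant covector $\gamma$.
\end{lem}

\begin{proof}
Real affine functions $P$ of $z$, with complex coefficients, are harmonic for $g$. Put
$$\mathcal E(\rho)=\inf_P\fint_{B(x,\rho)}|h-P|\,dV,\qquad\mathcal F(\rho)=\rho^2\fint_{B(x,\rho)}|\Delta h|\,dV .$$
Subtract the best $P$ from $h$, and pass to the chart of Lemma \ref{affine} and the metric $\hat g$.

The gradient estimates for the Green function and for harmonic functions bound $\nabla h$ by $C(\mathcal E+\mathcal F)$ in $L^{a}(\B_{1/2},dV)$, for every $a<2n/(2n-1)$. By Lemma \ref{chart} and H\"older's inequality,
\begin{equation}\label{grad}
\|dh\|_{L^s(\B_{1/2},dy)}\le N(\mathcal E(\rho)+\mathcal F(\rho)).
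\end{equation}
The cofactor matrix $U=(\det\hat g)\,\hat g^{-1}$ is divergence free, so
$$\Delta_Ih=\partial_i\big((I-U)^{i\bar j}h_{\bar j}\big)+(\det\hat g)\,\Delta_{\hat g}h .$$
Restrict $(I-U)^{i\bar j}h_{\bar j}$ and the last term to $\B_{1/2}$, and let $h_1$ be the Newtonian potential of the resulting right side. As $\|I-U\|_{L^{4n}}\le N\varepsilon$, we get $\|h_1\|_{L^s}\le N(\varepsilon\mathcal E+\mathcal F)$. The function $h-h_1$ is Euclidean harmonic on $\B_{1/2}$. It is therefore within $N\theta^2(\mathcal E+\mathcal F)$ of an affine function on $\B_{2\theta}$. Choosing first $\theta$ and then $\varepsilon$ small, we obtain
$$\mathcal E(\theta\rho)\le\theta^{2-\kappa}\mathcal E(\rho)+C\mathcal F(\rho).$$

By \eqref{balls}, $\mathcal F(\rho)\le C\rho^{2-N\kappa}m$ for $t\le\rho\le1$. Iteration gives the same bound for $\mathcal E(\rho)$. Now apply \eqref{grad} with $\rho=Ct^{1-\kappa}$. If this radius exceeds $1$, use instead the gradient estimate on $\B_2(x)$.
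\end{proof}

For $x\in\B_1$ and a constant $(1,0)$-vector $V$, define
$$\M_t(x)=I+\int_t^8\bar T_u(x)\,\frac{du}u,\qquad|V|_t^2=\M_t(x)(V,\bar V).$$
Let $g_V$ be the row $V^ig_{i\bar j}$. The next lemma says that $g_V$ is regular if the Ricci curvature is small in the direction $V$, however large it is in other directions.

\begin{lem}\label{row}
For $t\le2$ we have $\|V\psi_0\|_{s,t}\preceq|V|_t$, and $\|g_V-\gamma_t\|_{s,t}\preceq t|V|_t$ for some constant $\gamma_t$.
\end{lem}

\begin{proof}
We have $\bar\partial(V\psi_0)=\Ric(V,\cdot)$ and $\|d\psi_0\|_{L^1(\B_5)}\le C$. By the Cauchy-Schwarz inequality and \eqref{lelong},
$$u\|\Ric(V,\cdot)\|_{1,u}\le C\big(u^2\tr\bar T_u\big)^{1/2}\bar T_u(V,\bar V)^{1/2}\le C\,\bar T_u(V,\bar V)^{1/2}.$$
Apply the Bochner-Martinelli formula, with a cutoff supported in $\B_4(x)$. Use Young's inequality on $\B_{2t}(x)$ and the bound $|y|^{1-2n}$ for the kernel outside. This gives
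$$\|V\psi_0\|_{s,t}\le C|V|+C\int_t^8\bar T_u(V,\bar V)^{1/2}\,\frac{du}u\preceq|V|_t .$$
The function $h=V\phi$ satisfies $\Delta h=-V\psi_0$ and $\bar\partial h=g_V$. Since $|V|_t$ decreases in $t$, the second estimate follows from Lemma \ref{camp}.
\end{proof}

\subsection{Comparison with the linearized curvature}

Let $\chi\ge0$ be a smooth radial function of integral one supported in $\B_{\sqrt{c_0}}$. Let $\tilde\chi$ be the compactly supported radial function with $\nabla\tilde\chi=-4y\chi$. For a constant metric $A\ge c_0I$, let $\chi_t$ and $\tilde\chi_t$ be the dilates of these functions by $t$ in $A$-orthonormal coordinates, normalized to keep their integrals. They are supported in $\B_t$, their derivatives of order $j\le5$ are bounded by $C|A|^Nt^{-2n-j}$, and
\begin{equation}\label{moll}
\partial_t\chi_t=t\,\Delta_A\tilde\chi_t .
\end{equation}
Define
$$(\K_A^{u,t}v)_{i\bar jk\bar l}=-\int_u^t(v_{i\bar jk\bar l}*\tilde\chi_\tau)\,\tau\,d\tau,\qquad\K_A=\K_A^{0,1}.$$
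With $\chi_0$ the Dirac mass, \eqref{moll} gives
\begin{equation}\label{K}
v_{i\bar jk\bar l}=v_{i\bar jk\bar l}*\chi_1+(\K_A\Delta_Av)_{i\bar jk\bar l},\qquad
A^{k\bar l}(\K_A^{u,t}v)_{i\bar jk\bar l}=v_{i\bar j}*(\chi_u-\chi_t).
\end{equation}

Call $x\in\B_1$ \emph{$\Lambda$-good} if $|g(x)|\le\Lambda^\kappa$ and $\tr\bar T_t(x)\le\Lambda$ for all $t\le8$. We take $q\ge1/\kappa$. By the maximal theorem, the points which are not good then have measure at most $C/\Lambda$. Put $r=\Lambda^{-4}$ and $\M=\M_{r^2}$.

\begin{prop}\label{nonlin}
At a $\Lambda$-good point $x$, with $A=g(x)$,
$$|\Rm(x)-\K_A\psi(x)|\le C\Lambda^{N\kappa}\sigma(\M(x))^{1/2}.$$
Moreover $\int_{\B_1}\sigma(\M)\le C\log^3\Lambda$.
\end{prop}

\begin{proof}
The mean of $\psi$ on balls of radius $t$ is psh and has complex Hessian $\bar T_t$. By \eqref{lelong} it is bounded by $C\log\Lambda$ for $r^2\le t\le8$. So \eqref{cln} gives $\int_{\B_1}\sigma(\bar T_t,\bar T_u)\le C\log\Lambda$ for $t,u$ in this range, and the last assertion follows.

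For the main assertion, write $|V|_\M=|V|_{r^2}$. Put $b_t=\lambda_1(\M)^{1/2}$ for $t\ge r$, and $b_t=\Lambda^{1/2}$ for $t<r$. Since $x$ is good, $|V|_t\preceq\Lambda^{1/2}|V|$ for all $t$.

\emph{Step 1: first order expansion.} The constants of Lemma \ref{row} satisfy $|\gamma_t-\gamma_{t/2}|\preceq t|V|_{t/2}$, and they tend to $g_V(x)$. Sum over dyadic radii. Those below $2r^2$ contribute at most $Cr|V|$. Hence
\begin{equation}\label{first}
\|g_V-g_V(x)\|_{s,t}\preceq t|V|_\M\quad(r\le t\le2),\qquad\|g-A\|_{s,t}\preceq tb_t\quad(t\le2).
\end{equation}

\emph{Step 2: higher integrability.} We claim that
\begin{equation}\label{high}
\|g-A\|_{q/2,t}\preceq tb_t .
\end{equation}
By \eqref{balls} we may assume that $t$ is small. Choose $\rho=Ct^{1-\kappa}$ so that $\B_{2t}(x)\subset B(x,\rho)$.

For a constant unit covector $\xi$, Bochner's formula gives $\Delta|\xi|_g^2\ge-C\delta$. Also $|g^{-1}-A^{-1}|\le C|g-A|$. Apply the mean value inequality on $B(x,2\rho)$ to the positive part of $|\xi|_g^2-|\xi|_A^2$, and use \eqref{balls} and \eqref{first}. This yields
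$$g^{-1}\le(1+\alpha)A^{-1}\quad\text{on }\B_{2t}(x),\qquad\alpha\preceq tb_t .$$
Taking determinants and using $|\nabla\phi|_g\le C$, we find that the psh function $\psi-\psi(x)$ is at most $n\alpha+C\rho$ on $\B_{2t}(x)$. By \eqref{skoda}, $\|\psi_0-\psi_0(x)\|_{q,t}\preceq tb_t$.

The eigenvalues $\nu_i$ of $Ag^{-1}$ satisfy $\log\nu_i\le\alpha$ and $\sum\log\nu_i=\psi_0-\psi_0(x)$. So $|\log\nu_i|\le n\alpha+|\psi_0-\psi_0(x)|$. Since $|g-A|\le C|A||g|\max_i|\log\nu_i|$, the claim follows from H\"older's inequality and \eqref{balls}.

\emph{Step 3: second order expansion.} Put
$$Q=\tr(A^{-1}g)-n-\log\det(A^{-1}g).$$
Then $|Q|\le C|g-A|^2$, because $g,A\ge c_0I$, and
\begin{equation}\label{Q}
\Delta_A\phi=Q-\psi_0+\mathrm{const},\qquad\Delta_Ag=\ddb Q-\Ric .
\end{equation}
We have $\|Q\|_{2,t}\preceq\Lambda t^2$ by \eqref{high}, and $\|\Ric\|_{1,t}\le C\Lambda$.

Apply \eqref{moll} to $g$. Integration from $t$ to $1$ gives $|\nabla^2(g*\chi_t)|\preceq\Lambda$ on $\B_t(x)$. Integration from $0$ to $t$ gives $\|g-g*\chi_t\|_{s,t}\preceq\Lambda t^2$; here we use Young's inequality for the term $\Ric$ and Plancherel's theorem for the term $\ddb Q$. So $g$ is this close to an affine function at every radius. Comparing consecutive dyadic radii, we get
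\begin{equation}\label{second}
\|g-A-L\|_{s,t}\preceq\Lambda t^2,
\end{equation}
where $L$ is the linear term in the Taylor expansion of $g$ at $x$. Taking $t=r$ in \eqref{first} and \eqref{second},
\begin{equation}\label{gamma}
|dg_V(x)|\le C\Lambda^{N\kappa}|V|_\M .
\end{equation}
Let $Q_2=\frac12\tr(A^{-1}L)^2$, which is a quadratic polynomial. Taylor's formula, \eqref{high} and \eqref{second} give
\begin{equation}\label{Q2}
\|Q-Q_2\|_{1,t}\preceq\Lambda^{3/2}t^3 .
\end{equation}

\emph{Step 4: the curvature.} Let $W=\Rm(x)-\K_A\psi(x)$. From the formula for the curvature in coordinates, \eqref{K} and \eqref{Q},
$$W_{i\bar jk\bar l}=A^{a\bar b}\partial_kg_{i\bar b}\,\partial_{\bar l}g_{a\bar j}-\phi_{i\bar jk\bar l}*\chi_1-2\delta(\K_A\phi)_{i\bar jk\bar l}-(\K_AQ)_{i\bar jk\bar l},$$
evaluated at $x$. We show that
\begin{equation}\label{WV}
|V^iW_{i\bar jk\bar l}|\le C\Lambda^{N\kappa}\lambda_1(\M)^{1/2}|V|_\M .
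\end{equation}
The first term obeys this bound by \eqref{gamma}, and the second is at most $C\Lambda^{N\kappa}$. In the third, the integrand $t\,\ddb(g-A)*\tilde\chi_t$ is $\preceq b_t$ by \eqref{first}, which is enough.

We split the last term at $t=r$. The fourth derivatives of $Q_2$ vanish, so \eqref{Q2} gives
$$|\K_A^{0,r}Q(x)|\le C\int_0^r\Lambda^{3/2}(\Lambda/t)^{N\kappa}dt\le C .$$
For the rest, let $U=(\det g/\det A)\,g^{-1}$. This matrix is divergence free, and $U(x)=A^{-1}$. With $h=V\phi$ we have $VQ=\Delta_Ah+V\psi_0$ and $\Delta h=-V\psi_0$. Hence
$$VQ=\partial_i\Big((A^{i\bar j}-U^{i\bar j})\big(h_{\bar j}-h_{\bar j}(x)\big)\Big)+\Big(1-\frac{\det g}{\det A}\Big)V\psi_0 .$$
By \eqref{high} and \eqref{balls}, the factors $A^{-1}-U$ and $1-\det g/\det A$ have norm $\|\cdot\|_{4n,t}\preceq tb_t$. Recall that $\bar\partial h=g_V$. By \eqref{first} and Lemma \ref{row}, for $r\le t\le1$,
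$$|\nabla^3(VQ)*\tilde\chi_t(x)|\preceq t^{-4}\cdot tb_t\cdot t|V|_\M+t^{-3}\cdot tb_t\cdot|V|_\M .$$
Integrating against $t\,dt$ over $[r,1]$ proves \eqref{WV}.

Finally, take an orthonormal basis of eigenvectors of $\M$, the first belonging to $\lambda_1(\M)$. The tensor $W$ has the symmetries of a K\"ahler curvature tensor. So \eqref{WV} bounds every component other than $W_{1\bar11\bar1}$ by $C\Lambda^{N\kappa}\sigma(\M)^{1/2}$. By \eqref{K}, the double trace of $W$ with respect to $A$ is $\tr_A(T*\chi_1)-2n\delta$, which is at most $C\Lambda^{N\kappa}$ in absolute value. Since $A^{1\bar1}\ge\Lambda^{-\kappa}$, this bounds the remaining component.
\end{proof}

\subsection{A maximal inequality}

In this subsection and the next, $\psi$ may be any smooth strictly psh function on $\B_{100}$ with bounded $L^1$ norm. Put
$$\mathcal D(x)=\sup_{0<t\le2}\sigma(\bar T_t(x))^{1/2}.$$
The maximal function of $\tr T$ is only in weak $L^1$. The function $\mathcal D$ is much better.

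\begin{prop}\label{max}
$\|\mathcal D\|_{L^p(\B_2)}\le C$ for every $p<2$.
\end{prop}

\begin{proof}
We show that for large $\Lambda$ we have $\mathcal D^2\le C\Lambda$ outside a set of measure $C\Lambda^{-1}\log^5\Lambda$.

\emph{Step 1: reduction to a bounded function.} Discard the points at which $\psi<-C\log\Lambda$, and those at which the maximal function of $\tr T$ or of $|d\psi|$ exceeds $\Lambda$. They have measure at most $C/\Lambda$. At any remaining point $x\in\B_2$, and for $t\le8$,
$$\sup_{\B_{2t}(x)}\psi-\psi(x)\le m_t:=C\min(\log\Lambda,\Lambda t).$$
The second bound holds because the left side is at most $C\|\psi-\psi(x)\|_{1,4t}$.

Let $K=C_0\log^2\Lambda$ with $C_0$ large, and let $\tilde\psi$ be a regularized maximum of $\psi$ and $-K$. By \eqref{skoda},
$$\|\tilde\psi-\psi\|_{1,t}\le Cm_te^{-cK/m_t}\le Ct^2 .$$
For the last inequality use $m_t\le C\log\Lambda$ when $t\ge\Lambda^{-2}$, and $m_t\le C\sqrt t$ otherwise. Put $\psi'=\tilde\psi+|z|^2$ and $T'=\ddb\psi'$. Testing against cutoff functions gives
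$$\bar T_t(x)\le C\bar T'_{2t}(x),\qquad\tr\bar T'_{2t}(x)\le C\Lambda\qquad(t\le2).$$
So it suffices to bound $\sigma(\bar T'_t(x))$ for $t\le4$.

Take a regularized maximum of $\psi'$ with a large multiple of $K(|z|^2-50^2)$. This leaves $\psi'$ unchanged on $\B_{40}$ and extends it to a smooth psh function on $\mathbb C^n$ with $|\psi'|\le K'(1+|z|^2)$, where $K'=CK$.

\emph{Step 2: partial balayage.} For $\ell\ge nK'$, let $\Psi_\ell$ be the least function which is at least $\psi'$ and for which $\Psi_\ell-\ell|z|^2/n$ is superharmonic. The function $K'(1+|z|^2)$ is a competitor, so $\Psi_\ell$ exists and is bounded by $CK$ on $\B_{40}$. It is continuous, and $\Delta_I\Psi_\ell=\ell$ on the open set $\{\Psi_\ell>\psi'\}$.

The function $\Psi_\ell$ is psh. Indeed, for $v\in\mathbb C^n$, the mean of $\Psi_\ell(\cdot+e^{i\theta}v)$ over $\theta$ is another competitor, because $\psi'$ is psh. It is therefore at least $\Psi_\ell$.

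Let $\ell$ run over the numbers $2^jnK'$ below $C\Lambda$, and put
$$\nu=\sum_\ell\sigma(T',\ddb\Psi_\ell).$$
By \eqref{cln}, this is a positive measure of mass at most $CK^2\log\Lambda$ on $\B_6$.

\emph{Step 3.} If $\Psi_\ell(y)=\psi'(y)$, then the mean of $\psi'-\psi'(y)$ on a sphere of radius $u$ about $y$ is at most $C\ell u^2$. Hence $\tr\bar T'_{u/2}(y)\le C\ell$. So there is a constant $C_1$ such that $\tr\bar T'_t(x)\ge C_1\ell$ implies $\Psi_\ell>\psi'$ on $\B_{2t}(x)$.

If $\tr\bar T'_t(x)<C_1nK'$, then $\sigma(\bar T'_t(x))\le\Lambda$. Otherwise choose $\ell$ with $C_1\ell\le\tr\bar T'_t(x)<2C_1\ell$. On $\B_{2t}(x)$ the matrix $\ddb\Psi_\ell$ is nonnegative, has trace $\ell$, and has harmonic entries. By Harnack's inequality it is at least $c\,\ddb\Psi_\ell(x)$ on $\B_t(x)$. Therefore
$$\sigma(\bar T'_t(x))\le C\ell\,\lambda_2(\bar T'_t(x))\le C\sigma\big(\bar T'_t(x),\ddb\Psi_\ell(x)\big)\le C\,\frac{\nu(\B_t(x))}{|\B_t|}.$$
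By the maximal theorem, the right side is at most $C\Lambda$ for all $t\le4$, outside a set of measure $C\Lambda^{-1}K^2\log\Lambda$.
\end{proof}

\subsection{The linearized curvature}

For a nonnegative Hermitian matrix $P$ put $F_A(P)_{i\bar jk\bar l}=P_{i\bar j}P_{k\bar l}/\tr_AP$.

\begin{prop}\label{linear}
Let $a\ge1$ and $f=\sup|\K_A\psi-F_A(T)|$, the supremum being over all $A$ with $c_0I\le A\le aI$. Then $\|f\|_{L^p(\B_1)}\le Ca^N$ for $1\le p<2$.
\end{prop}

\begin{proof}
In this proof $C$ may contain a factor $a^N$. Write $T_t=T*\chi_t$ and
$$E_A^t=\K_A^{t,1}\psi-F_A(T_t),$$
so that $f=\sup_A|E^0_A|$. We claim that for $x\in\B_2$ and $t\le1$,
\begin{equation}\label{osc}
\Big(\fint_{\B_t(x)}\sup_A|E^0_A-E^t_A|^{1/2}\Big)^2\le C\mathcal D(x),\qquad
\sup_{\B_t(x)}|\nabla(E_A^{t/2}-E_A^t)|\le\frac{C\mathcal D(x)}t .
\end{equation}

Choose unitary coordinates in which $\bar T_{2t}(x)$ is diagonal, with entries $\lambda_1\ge\lambda_2\ge\cdots$. For a matrix $P$, let $P^\circ$ be $P$ with its $(1,\bar1)$ entry replaced by zero. By the Cauchy-Schwarz inequality,
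$$\|T^\circ\|_{1,2t}\le C(\lambda_1\lambda_2)^{1/2}\le C\mathcal D(x).$$
Let $\mathbf e=dz^1\otimes d\bar z^1\otimes dz^1\otimes d\bar z^1$, and write
$$F_A(P)=\frac{P_{1\bar1}}{A^{1\bar1}}\,\mathbf e+G(P).$$
The function $G$ is homogeneous of degree one, is smooth for $P\neq0$, and vanishes when $P^\circ=0$. Thus
\begin{equation}\label{G}
|G(P)|\le C|P^\circ|,\qquad|dG_P(\dot P)|\le C|\dot P^\circ|+C|\dot P_{1\bar1}|\,|P^\circ|/\tr P .
\end{equation}

Every component of $\K_A^{u,t}\psi$ with an index different from $1$ is obtained from an entry of $T^\circ$ by convolution with a kernel $-\int_u^t\partial_k\partial_{\bar l}\tilde\chi_\tau\,\tau\,d\tau$. The remaining component is determined by these and by the double trace, which is $\tr_A(T_u-T_t)$ by \eqref{K}. It follows that
\begin{equation}\label{cancel}
E_A^u-E_A^t=\mathcal S_A^{u,t}T^\circ+G(T_t)-G(T_u),
\end{equation}
where $\mathcal S_A^{u,t}$ is a combination of these kernels, of $\chi_u$ and of $\chi_t$, with coefficients depending smoothly on $A$. The terms linear in $T_{1\bar1}$ have cancelled.

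Take $u=0$. Then $\mathcal S_A^{0,t}$ is a Calder\'on-Zygmund operator, uniformly in $t$, and so are its derivatives with respect to $A$. By the Sobolev embedding in the variable $A$, the function $\sup_A|\mathcal S_A^{0,t}T^\circ|$ is dominated by a Calder\'on-Zygmund operator with values in a Hilbert space. Such an operator is of weak type $(1,1)$. Only the values of $T^\circ$ on $\B_{2t}(x)$ enter, so Kolmogorov's inequality and \eqref{G} give the first estimate in \eqref{osc}.

Take $u=t/2$. On $\B_t(x)$, the gradients of $\mathcal S_A^{u,t}T^\circ$, $T_u^\circ$ and $T_t^\circ$ are at most $C\mathcal D(x)/t$. Since $\chi$ is smooth and nonnegative, $|\nabla\chi|^2\le C\chi$. Hence, for $\tau=u$ and $\tau=t$,
$$|\nabla(T_\tau)_{1\bar1}|\le Ct^{-1}(\lambda_1\tr T_\tau)^{1/2},\qquad|T_\tau^\circ|\le C(\lambda_2\tr T_\tau)^{1/2}.$$
By \eqref{G}, $|\nabla G(T_\tau)|\le C\mathcal D(x)/t$. This proves the second estimate in \eqref{osc}.

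The function $E_A^1=-F_A(T_1)$ is bounded and Lipschitz. Summing the second estimate over dyadic radii gives $t|\nabla E_A^t|\le C(1+\mathcal D(x))$ on $\B_t(x)$, for $t=2^{-j}$. Together with the first estimate, this yields
$$\fint_{\B_t(x)}\Big|f^{1/2}-\sup_A|E_A^t(x)|^{1/2}\Big|\le C(1+\mathcal D(x))^{1/2}.$$
So on each cube of diameter one meeting $\B_1$, the sharp maximal function of $f^{1/2}$ is at most $C(1+\mathcal D)^{1/2}$. The case $t=1$ bounds the mean of $f^{1/2}$ on the cube. The Fefferman-Stein inequality \cite{FS} in $L^{2p}$ and Proposition \ref{max} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lin}]
After a dilation we may work on $\B_{100}$. Mollify $u$ and add a small multiple of $|z|^4$. By \eqref{K} and Proposition \ref{linear} with $A=I$, the expression in the theorem is bounded in $L^p(\B_1)$, uniformly in the regularization. The measures $F_I$ of the regularized currents converge weakly to $F_I(T)$, by Reshetnyak's continuity theorem. So the bound passes to the limit.
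\end{proof}

\subsection{End of the estimate}

Let $E=\Rm-S\,e\otimes\bar e\otimes e\otimes\bar e$. Since $g\ge c_0I$, norms of covariant tensors with respect to $g$ are bounded by a constant times their Euclidean norms.

The forms $T$ and $\Ric$ have the same eigenspaces with respect to $g$, and $\tr_gT=S+2n\delta$. The second eigenvalue of $T(x)$ with respect to $g$ is at most $C\mathcal D(x)$. Hence, with $A=g(x)$,
$$|F_A(T)-S\,e\otimes\bar e\otimes e\otimes\bar e|_g\le C(1+\mathcal D).$$

Given $\lambda\ge2$, take $\Lambda=\lambda^2$, and let $f$ be as in Proposition \ref{linear} with $a=\Lambda^\kappa$. At $\Lambda$-good points, Proposition \ref{nonlin} gives
$$|E|_g\le C\Lambda^{N\kappa}\sigma(\M)^{1/2}+Cf+C(1+\mathcal D).$$
Fix $p<p_1<p_2<2$. By Chebyshev's inequality and the three propositions,
$$\big|\{x\in\B_1:|E|_g>\lambda\}\big|\le C\lambda^{-2}+C\lambda^{-2+N\kappa}\log^3\lambda+C\lambda^{-p_2+N\kappa}.$$
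For small $\kappa$ this bounds $E$ in $L^{p_1}(\B_1,dy)$. For large $q$, H\"older's inequality and the bound for $\det g$ in $L^{q/n}$ then bound $E$ in $L^p(\B_1,dV)$. This proves the estimate in Theorem \ref{main}.

\section{Conical K\"ahler-Einstein Metrics}

We now prove Theorem \ref{conic}. The first two steps use the smoothing and the Chern-Lu argument of \cite{CDS,Yao}.

\emph{Step 1: smoothing.} Write $\omega_k=\omega_0+\sqrt{-1}\ddb\varphi_k$ with $\sup\varphi_k=0$, so that $\varphi_k\to0$ in $L^1$. With $b=|\mu|+1$, define $\psi_k$ by
$$\omega_k^n=e^{b\varphi_k-\psi_k}\omega_0^n .$$
Then
$$\sqrt{-1}\ddb\psi_k=\Ric(\omega_k)-\Ric(\omega_0)+b(\omega_k-\omega_0).$$
This current is at least $-C\omega_0$ and tends to zero. So $\psi_k$ tends to zero in $L^1$ after subtracting constants. By the theorem of Demailly and Koll\'ar \cite{DK} and the equality of volumes, the constants also tend to zero, and $\omega_k^n/\omega_0^n\to1$ in $L^{4n}$.

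The function $\psi_k$ is smooth off $D_k$ and tends to $-\infty$ along $D_k$. Its regularized maximum $\psi_{k,\epsilon}$ with $-1/\epsilon$ is therefore smooth, and $\sqrt{-1}\ddb\psi_{k,\epsilon}\ge-C\omega_0$. By the Aubin-Yau theorem there are smooth metrics $\omega_{k,\epsilon}=\omega_0+\sqrt{-1}\ddb\varphi_{k,\epsilon}$ with
$$\omega_{k,\epsilon}^n=e^{b\varphi_{k,\epsilon}-\psi_{k,\epsilon}}\omega_0^n,\qquad\Ric(\omega_{k,\epsilon})\ge-b\,\omega_{k,\epsilon}-C\omega_0 .$$
For each large $k$, the potentials $\varphi_{k,\epsilon}$ converge uniformly to $\varphi_k$ as $\epsilon\to0$, by the stability estimate \cite{GLZ}.

\emph{Step 2: the Ricci lower bound.} For large $k$ and small $\epsilon$ the potentials are uniformly bounded, by Ko\l odziej's estimate \cite{Ko}. The Chern-Lu inequality and the equation then give
$$c\,\omega_0\le\omega_{k,\epsilon}\le C\,\frac{\omega_{k,\epsilon}^n}{\omega_0^n}\,\omega_0,\qquad\Ric(\omega_{k,\epsilon})\ge-C\omega_{k,\epsilon}.$$
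By the Evans-Krylov theory, $\omega_{k,\epsilon}\to\omega_k$ smoothly on compact subsets of $X\setminus D_k$.

\emph{Step 3: almost Euclidean volume.} Let $\omega_k'=\omega_{k,\epsilon_k}$, where $\epsilon_k\to0$ so fast that $f_k=\omega_k'^n/\omega_0^n\to1$ in $L^{4n}$. The function $\tr_{\omega_0}\omega_k'-nf_k^{1/n}$ is nonnegative, and its integral tends to zero because $[\omega_k']=[\omega_0]$. So $\omega_k'\to\omega_0$ in measure, and by Step 2 also in $L^{2n}$.

Let $u_k$ be the $\omega_k'$-distance from any point $x_k$. Then $|du_k|_{\omega_0}$ is bounded by functions tending to $1$ in $L^{4n}$. By Morrey's compact embedding, subsequences of $u_k$ converge uniformly, and every limit is $1$-Lipschitz for $\omega_0$. Hence
$$d_{\omega_k'}\le d_{\omega_0}+o(1)\quad\text{uniformly on }X\times X .$$
The volume forms converge in $L^1$. So there is a fixed $\rho>0$ such that, for large $k$, every $\omega_k'$-ball of radius $\rho$ satisfies the hypotheses of Theorem \ref{main} after rescaling. A bounded number of balls of radius $\rho/2$ cover $X$. Therefore
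$$\int_X\big(|\Rm(\omega_k')|-|S(\omega_k')|\big)_+^p\,\omega_k'^n\le C .$$
This holds however fast $\epsilon_k\to0$. On $X\setminus D_k$ we have $S(\omega_k)=n\mu$. Fatou's lemma now gives the bound in Theorem \ref{conic}.

\emph{Step 4: failure for $p=2$.} Let $X$ be an abelian surface, $L$ a very ample line bundle, and $\omega_0$ the flat metric in the class of the curvature forms of $L$. By \cite{SZ} there are smooth curves $Y_k\in|kL|$ with $\frac1k[Y_k]\to\omega_0$. By \cite{JMR} there are conical metrics of angle $2\pi(1-1/k)$ with
$$\Ric(\omega_k)=-\omega_k+\tfrac1k[Y_k].$$
By \cite{DK,GLZ} we have $\omega_k\to\omega_0$, and hence $\Ric(\omega_k)\to0$.

The Gauss-Bonnet formula for conical K\"ahler-Einstein surfaces \cite{AL,SW} says that $\int_{X\setminus Y_k}|\Rm(\omega_k)|^2\omega_k^2$ is a fixed positive multiple of
$$\chi(X)-\tfrac1k\chi(Y_k)=k\,(L\cdot L).$$
This tends to infinity, so Theorem \ref{conic} fails for $p=2$. Steps 1--3 would deduce that case from the case $p=2$ of Theorem \ref{main}, so the latter fails as well. Products with flat tori give the same conclusion in every dimension $n\ge2$.

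\section{Further Questions}

It is natural to ask whether Theorem \ref{main} holds on every noncollapsed K\"ahler ball with Ricci curvature bounded below. Propositions \ref{max} and \ref{linear} do not use any smallness. It enters through the integrability of the volume density and through Lemma \ref{camp}. Near a cone of definite angle the affine functions in that lemma would have to be replaced by functions adapted to the cone, and we have not done this.

We also do not know whether $\delta$ can be chosen independently of $p$, or whether the error term is bounded in weak $L^2$.

\end{document}
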